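# Non-Vanishing Lyapunov Exponents on Strictly Convex Billiards

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask whether the billiard inside a convex table with continuous, positive curvature can be hyperbolic on almost all of its phase space. We show that it can, in every dimension. The tables whose billiard map has simple Lyapunov spectrum at almost every point, and hence no zero exponent, are dense among the strictly convex $C^2$ tables. In particular, the disc and the ball are $C^2$ limits of such tables.

The proof combines rapidly oscillating normal perturbations, Ledrappier's Invariance Principle and Mahler's inequality for polynomials.

## 1. Introduction

Let $Q\subset\mathbb R^{d+1}$, $d\ge1$, be a compact convex body whose boundary is $C^2$ and has positive principal curvatures. We call $Q$ a *table*. A particle travels along straight lines in $Q$ and bounces elastically at $\partial Q$. Its state after a bounce is a pair $z=(x,v)$, where $x\in\partial Q$ and the unit vector $v$ makes an angle $\theta<\pi/2$ with the inward normal.

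These pairs form the phase space $\mathcal A_Q$. The billiard map $T$ is a symplectic $C^1$ diffeomorphism of $\mathcal A_Q$, and it preserves the probability measure $\mu_Q$ proportional to $\cos\theta\,dx\,dv$.

At almost every point $T$ has Lyapunov exponents $\lambda_1\ge\dots\ge\lambda_{2d}$, with $\lambda_{2d+1-k}=-\lambda_k$. The billiard is called *hyperbolic* if almost everywhere none of them is zero. Its spectrum is *simple* at a point if the $2d$ exponents are distinct there. By the symmetry, a simple spectrum does not contain zero.

We prove that every table can be $C^2$-approximated by tables whose billiard has simple spectrum almost everywhere. Thus hyperbolicity is a dense property of strictly convex billiards.

Earlier work on smooth tables points the other way. In the plane, a sufficiently smooth table has invariant curves of positive total measure near the boundary of the phase space [18], so it is not hyperbolic. Dias Carneiro, Oliffson Kamphorst and Pinto de Carvalho [11] showed that elliptic islands are $C^2$-dense among the plane tables with an elliptic 2-periodic orbit. They asked whether every sufficiently differentiable table has an elliptic orbit. Generic tables do have horseshoes [5, 24], but this says nothing about typical points.

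The classical hyperbolic convex billiards, such as the stadium and its generalizations [8, 12, 22], have corners or jumps of curvature. Bunimovich and Grigo [10] asked how smooth a convex chaotic table can be, and found stable periodic orbits in $C^2$ smoothings of the stadium. Fan and Hasselblatt [13, 14] have recently announced strictly convex plane tables that are uniformly hyperbolic, and ergodic. In higher dimensions astigmatism is a further obstacle [23], and the convex examples of [9] are built from flat and cylindrical pieces. We know of no earlier hyperbolic example with $C^2$ boundary and positive curvature, even in the plane.

For cocycles over a *fixed* map, the density of non-zero or simple exponents is known in several settings [1, 2, 17]. Random matrix products have such exponents by the theory of Furstenberg and his successors [15, 16, 19]. Neither fact applies directly here, because a change in the curvature also changes the orbits. We proceed instead as follows. A fine ripple on the boundary imitates independent random curvatures for a long but finite time. A much weaker randomness then suffices to keep the exponents from collapsing afterwards, and this weaker randomness is imitated in its turn by a finer ripple. Repeating the procedure removes all the randomness in the limit.

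Section 2 recalls the derivative of the billiard map. Sections 3 and 4 study billiards with random curvatures: their spectrum is simple, and their exponents can be estimated in finite time. Section 5 realizes random curvatures by normal perturbations, and Section 6 uses this to reduce the randomness. Section 7 contains the main theorem. We end with comments and open questions.

## 2. The Derivative of the Billiard Map

Given a unit vector $\nu$, let $K_Q(\nu)$ be the curvature operator of $\partial Q$ at the point with inward normal $\nu$. We regard it as a symmetric matrix on $\mathbb R^{d+1}$ that vanishes on $\nu$. With $d_H$ the Hausdorff distance, put
$$\operatorname{dist}(Q,Q')=d_H(Q,Q')+\sup_\nu\|K_Q(\nu)-K_{Q'}(\nu)\|.$$
If $h$ is the support function of $Q$, the inverse of the curvature operator is $\nabla^2h+hI$ [21, §2.5]. So this distance defines the $C^2$ topology, and real analytic tables are dense.

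We fix a closed ball $\mathcal B$ in the space of tables, so small that it is complete and that the principal curvatures of all its members lie in an interval $[\kappa_-,\kappa_+]\subset(0,\infty)$. The letter $C$ denotes positive constants that depend only on $d$ and $\mathcal B$.

Along an orbit $(x_j,v_j)$, let $\nu_j$ be the inward normal at $x_j$, let $\cos\theta_j=\langle v_j,\nu_j\rangle$, and let $\ell_j=|x_{j+1}-x_j|$. By Blaschke's rolling theorem,
$$\frac{2\cos\theta_i}{\kappa_+}\le\ell_j\le\frac{2\cos\theta_i}{\kappa_-}\qquad\text{for } i=j,\ j+1.\tag{1}$$

**Definition 2.1.** An *$n$-chain* is a list $\mathbf c=(x_j,v_j,\nu_j,K_j)_{0\le j\le n}$ with the following properties. The points, velocities and normals obey the laws of flight and reflection, with $\ell_j>0$ and $\cos\theta_j>0$. Each $K_j$ is an arbitrary symmetric matrix that vanishes on $\nu_j$.

Every $z\in\mathcal A_Q$ determines an $n$-chain, in which $K_j=K_Q(\nu_j)$.

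A tangent vector at $(x_j,v_j)$ is described by its transversal Jacobi field $(q,p)\in v_j^\perp\times v_j^\perp$. Choose orthonormal bases of the spaces $v_j^\perp$ that correspond under the reflections, and put
$$U(\ell)=\begin{pmatrix}I&\ell I\\0&I\end{pmatrix},\qquad S(X)=\begin{pmatrix}I&0\\-X&I\end{pmatrix}.$$
The usual mirror formula says that $DT^n$ is the symplectic matrix
$$A^n=S(\Theta_n)U(\ell_{n-1})\cdots S(\Theta_1)U(\ell_0),\qquad \Theta_j=2\cos\theta_j\,P_j^tK_jP_j.\tag{2}$$
Here $P_j:v_j^\perp\to\nu_j^\perp$ is the projection along $v_j$. It satisfies $\|P_j\|\le1/\cos\theta_j$ and $\|P_j^{-1}\|\le1$.

Formula (2) makes sense for any $n$-chain. So do the continuous functions
$$s_k^n=\frac1n\log\|\wedge^kA^n\|,\qquad 0\le k\le d+1.$$
We have $s_0^n=0$ and, since $A^n$ is symplectic, $s_{d+1}^n=s_{d-1}^n$. For chains that satisfy (1) and $\|K_j\|\le\kappa_++2$,
$$0\le s_k^n\le\frac Cn\sum_{j=1}^n\big(1+|\log\cos\theta_j|\big).\tag{3}$$

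The distribution of $\theta_j$ under $\mu_Q$ depends neither on $j$ nor on $Q$, and $\log\cos\theta_j$ is integrable. Hence Oseledets' theorem applies. The norm of $(q,p)$ differs from the usual norm on phase space by a factor at most $C/\cos\theta$, so both norms give the same exponents.

**Lemma 2.2.** *If $Q\in\mathcal B$ is analytic, then the reflection points of almost every orbit are pairwise distinct.*

**Proof:** Fix $n\ge1$. The function $|x_n-x_0|^2$ is analytic on the connected manifold $\mathcal A_Q$. When $\cos\theta_0$ is small, (1) shows that $\cos\theta_1,\dots,\cos\theta_n$ are small too. Then $v_0,\dots,v_{n-1}$ are nearly equal, so $x_n\ne x_0$. The function is therefore not identically zero, and its zero set is null. The invariance of $\mu_Q$ gives the same conclusion for $x_{i+n}$ and $x_i$. $\diamondsuit$

## 3. Random Curvatures

Fix unit vectors $e_1,\dots,e_p$ such that the matrices $e_ie_i^t$ form a basis of the symmetric matrices on $\mathbb R^{d+1}$. Let $\vartheta_1,\dots,\vartheta_p$ be independent uniform angles, and put
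$$W=\frac1p\sum_{i=1}^p\cos\vartheta_i\;e_ie_i^t.$$
Then $\|W\|\le1$, and the law of $W$ is absolutely continuous. For a symmetric matrix $M$ we write $M^\nu=\pi_\nu M\pi_\nu$, where $\pi_\nu$ is the orthogonal projection onto $\nu^\perp$.

**Definition 3.1.** Let $Q\in\mathcal B$ and $a,b\in[0,1]$. Let $W_j,W_j'$, $j\in\mathbb Z$, be independent copies of $W$. Choose $z$ according to $\mu_Q$, form its $n$-chain, and replace each $K_j$ by
$$K_j+(aW_j+bW_j')^{\nu_j}.$$
We denote the law of the resulting chain by $D_n(Q,a,b)$, and we put
$$\Lambda_k^n(Q,a,b)=\int s_k^n\,dD_n(Q,a,b),\qquad \Lambda_k(Q,a,b)=\inf_n\Lambda_k^n(Q,a,b).$$
Final arguments equal to zero are omitted. Thus $D_n(Q)$ is the law of the chains of the true billiard.

The randomness does not affect the orbit. It only changes the matrices (2), which now form a cocycle over the product of $T$ with a Bernoulli shift. By Kingman's theorem, $\Lambda_k=\lim_n\Lambda_k^n$, and this is the mean value of the sum of the $k$ largest exponents of that cocycle.

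We use the weak topology on laws. The law $D_n(Q,a,b)$ depends continuously on $(Q,a,b)$. Along any convergent sequence of these laws, (3) makes $s_k^r$ uniformly integrable for $r\le n$, so the numbers $\Lambda_k^r$ converge as well. In particular, $\Lambda_k^n$ is continuous in $(Q,a,b)$ and $\Lambda_k$ is upper semicontinuous.

The randomness of a bounded number of reflections is enough to spread the matrix (2) over an open part of the group $\mathrm{Sp}=\mathrm{Sp}(2d,\mathbb R)$. To see this, put
$$J=\begin{pmatrix}0&I\\-I&0\end{pmatrix},\qquad \Pi_m(X_1,\dots,X_m)=S(X_m)J\cdots S(X_1)J,$$
where the $X_j$ are symmetric $d\times d$ matrices.

**Lemma 3.2.** *There is $m=m(d)$ such that the polynomial map $\Pi_m$ is a submersion into $\mathrm{Sp}$ at almost every point.*

**Proof:** We have $S(X_2)JS(X_1)J=-S(X_2)S(-X_1)^t$, and the matrices $S(X)$ and $S(X)^t$ generate $\mathrm{Sp}$. So the images of the maps $\Pi_{4r}$, $r\ge1$, cover $\mathrm{Sp}$. By Sard's theorem one of these maps has a regular point. Since it is polynomial, almost every point is then regular. $\diamondsuit$

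We keep this value of $m$ and write $\Pi=\Pi_m$. With $\Delta(c)=\operatorname{diag}(cI,c^{-1}I)$, direct multiplication gives
$$U(\ell)=S(-\ell^{-1}I)\,\Delta(\ell)J\,S(-\ell^{-1}I),$$
$$S(X)\Delta(c)=\Delta(c)S(c^2X),\qquad J\Delta(c)=\Delta(c^{-1})J.$$
Substitute the first identity in (2) and move the diagonal factors to the left. We obtain
$$A^m=\Delta(c)\,\Pi(X_1,\dots,X_m)\,S(-\ell_0^{-1}I),\qquad X_j=c_j\Theta_j+c_j'I.\tag{4}$$
The numbers $c,c_j,c_j'$ depend only on $\ell_0,\dots,\ell_{m-1}$. If $\rho=\min_{0\le j\le m}\cos\theta_j$, then (1) bounds $c^{\pm1}$, $c_j^{\pm1}$, $|c_j'|$ and $\ell_0^{-1}$ by $C\rho^{-C}$.

For $a>0$ and fixed $z$, the matrices $\Theta_1,\dots,\Theta_m$ are independent and have absolutely continuous laws. By (4) and Lemma 3.2, the law of $A^m$ is then absolutely continuous with respect to Haar measure on $\mathrm{Sp}$.

We will use the following theorem of Ledrappier [19]; see also [4].

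**Invariance Principle.** *Let $F$ be an invertible measure preserving map of a Lebesgue probability space. Let $\mathcal F$ be a $\sigma$-algebra with $F^{-1}\mathcal F\subset\mathcal F$, whose iterates generate the full $\sigma$-algebra. Let $B$ be an $\mathcal F$-measurable $GL(r,\mathbb R)$-valued cocycle with $\log\|B^{\pm1}\|$ integrable, whose exponents all coincide at almost every point. Then every measurable family $\eta_y$ of probabilities on $\mathbb{RP}^{r-1}$ satisfying $B(y)\eta_y=\eta_{F(y)}$ is $\mathcal F$-measurable mod $0$.*

**Proposition 3.3.** *Let $Q\in\mathcal B$, $a>0$ and $b=0$. Then the random cocycle has simple spectrum almost everywhere.*

**Proof:** Changing finitely many of the $W_j$ does not change the exponents. By Kolmogorov's zero-one law, they depend only on $z$. Suppose the proposition fails. Then, over an invariant set of points $z$ of positive measure, the Oseledets splitting $E_1\oplus\dots\oplus E_r$ has constant dimensions and some $E_i$ has dimension at least $2$. We restrict to this set and order the spaces by decreasing exponents.

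Let $\mathcal F^-$ be generated by $z$ and the $W_j$ with $j\le0$. Let $\mathcal F^+$ be generated by $z$ and the $W_j$ with $j\ge1$. The flags
$$F_j^-=E_1\oplus\dots\oplus E_j,\qquad F_j^+=E_j\oplus\dots\oplus E_r$$
are defined by backward and forward growth rates, respectively. So $F^-$ is $\mathcal F^-$-measurable and $F^+$ is $\mathcal F^+$-measurable. Put
$$V^-=F_i^-/F_{i-1}^-,\qquad V^+=F_i^+/F_{i+1}^+.$$
Both quotients are equivariantly isomorphic to $E_i$, and the cocycles induced on them have a single exponent. In suitably measurable orthonormal bases, the cocycle on $V^+$ is $\mathcal F^+$-measurable and the inverse of the cocycle on $V^-$ is $\mathcal F^-$-measurable. Their integrability is inherited from that of the original cocycle.

By the Krylov–Bogolyubov argument there is an invariant family of probabilities on the projective spaces $\mathbb P(E_i)$. Let $\eta^\pm$ be its images in $\mathbb P(V^\pm)$. The Invariance Principle, applied in both directions of time, shows that $\eta^\pm$ is $\mathcal F^\pm$-measurable.

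Now fix typical values of $z$ and of all the $W_j$ except $W_1,\dots,W_m$. This fixes $(F^-,\eta^-)$ at time $0$ and $(F^+,\eta^+)$ at time $m$. The matrix $g=A^m$ still has an absolutely continuous law. Therefore a set of $g\in\mathrm{Sp}$ of positive Haar measure has these two properties:

1. $gF_j^-$ is complementary to $F_{j+1}^+$ for every $j$;
2. the isomorphism $g_i:V^-\to V^+$, obtained by identifying both spaces with $gF_i^-\cap F_i^+$, takes $\eta^-$ to $\eta^+$.

Property 1 defines an open set, on which $g_i$ depends smoothly on $g$. If the exponent of $E_i$ is not zero, let $H=GL(V^+)$. If it is zero, then $V^-$ and $V^+$ are symplectic spaces, $g_i$ is symplectic, and we let $H=\mathrm{Sp}(V^+)$.

The flag $F^+$ consists of isotropic subspaces and their symplectic orthogonals. Its stabilizer in $\mathrm{Sp}$ thus acts on $V^+$ as the whole group $H$. The map $g\mapsto g_i$ is equivariant under left multiplication by this stabilizer, so it is a submersion onto an orbit of $H$.

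It follows that a subset of positive measure of this orbit takes $\eta^-$ to $\eta^+$. Hence the stabilizer of $\eta^+$ in $H$ has positive Haar measure. Being a closed subgroup, it contains the identity component of $H$. But in dimension at least $2$, neither the special linear group nor the symplectic group preserves a probability on projective space. This is a contradiction. $\diamondsuit$

## 4. Finite Time Estimates of the Exponents

In general, the growth of a cocycle over a finite time gives only an upper bound for its exponents. With random curvatures it gives a lower bound too. Averaging over a parameter to rule out cancellations is a familiar device; compare the Herman–Avila–Bochi formula [3]. What matters here is that the error does not depend on how wildly the curvature of $Q$ oscillates.

We use Mahler's inequality [20] in the following form. Let $P$ be a polynomial in $s$ variables, of degree at most $D$, and let $\|P\|$ be the largest absolute value of its coefficients. For independent uniform angles $\vartheta_i$,
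$$\mathbb E\log|P(\cos\vartheta_1,\dots,\cos\vartheta_s)|\ge\log\|P\|-\operatorname{const}(s,D).\tag{5}$$

**Proposition 4.1.** *For all $Q\in\mathcal B$, $a\in(0,1]$, $b\in[0,1]$, $n\ge1$ and $1\le k\le d$,*
$$\Lambda_k(Q,a,b)\ge\Lambda_k^n(Q,a,b)-\frac{\omega(a)}n,\qquad\text{where } \omega(a)=C\,(1+|\log a|).$$

**Proof:** Let $\mathcal I$ be the compact set of unit decomposable $k$-vectors that span isotropic subspaces of $\mathbb R^{2d}$. Take $\xi,\xi'\in\mathcal I$. The analytic function $g\mapsto\langle\xi',\wedge^kg\,\xi\rangle$ is not identically zero on the connected group $\mathrm{Sp}$, because this group acts transitively on isotropic $k$-planes. The image of $\Pi$ has interior, so the polynomial $X\mapsto\langle\xi',\wedge^k\Pi(X)\,\xi\rangle$ is not zero. By compactness,
$$\max_{|X|\le1}\big|\langle\xi',\wedge^k\Pi(X)\,\xi\rangle\big|\ge\frac1C\qquad\text{for all }\xi,\xi'\in\mathcal I.\tag{6}$$

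Split a product of length $n+m+n'$ as $B'gB$. Here $B$ contains the first $n$ steps, $g$ the next $m$ steps, and $B'$ the last $n'$ steps. The singular value decomposition of a symplectic matrix can be taken with symplectic orthogonal factors. So there are $\xi,\xi'\in\mathcal I$, depending only on $B$ and $B'$ respectively, such that
$$\|\wedge^k(B'gB)\|\ge\|\wedge^kB'\|\;\|\wedge^kB\|\;\big|\langle\xi',\wedge^kg\,\xi\rangle\big|.\tag{7}$$

Fix $z$, all the $W_j'$, and all the $W_j$ except the $m$ that enter $g$. Then $B$, $B'$, $\xi$ and $\xi'$ are fixed. The quantity $\langle\xi',\wedge^kg\,\xi\rangle$ becomes a polynomial $P(t)$, of bounded degree, in the $mp$ cosines $t$ that define the remaining $W_j$. We bound $\|P\|$ from below.

Write $g$ in the form (4), with $\rho$ the least value of $\cos\theta_j$ in the middle block. The two outer factors of (4) are symplectic, and they and their inverses have norm at most $C\rho^{-C}$. Moving them onto $\xi$ and $\xi'$ gives multiples of other elements of $\mathcal I$. By (6), there is an $X$ with $|X|\le1$ at which $|\langle\xi',\wedge^kg\,\xi\rangle|\ge\rho^C/C$.

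Moreover, $X$ is an affine function of $t$. By (2) and (4), its constant part has norm at most $C\rho^{-C}$, and its linear part has a right inverse of norm at most $Ca^{-1}\rho^{-C}$. So the chosen $X$ is attained at a real vector $t$ with $|t|\le Ca^{-1}\rho^{-C}$. Hence $\|P\|\ge(a\rho)^C/C$, and (5) gives
$$\mathbb E\log|P|\ge-C\,\big(1+|\log a|+|\log\rho|\big).$$

Put $u_n=n\Lambda_k^n(Q,a,b)$. Take logarithms in (7) and integrate. Since $\int|\log\rho|\,d\mu_Q\le C$, we get
$$u_{n+m+n'}\ge u_n+u_{n'}-C(1+|\log a|).$$
Apply this repeatedly to $r$ blocks of length $n$, separated by blocks of length $m$, and let $r\to\infty$. The result is
$$\Lambda_k(Q,a,b)\ge\frac{u_n-C(1+|\log a|)}{n+m}.$$
By (3), $0\le u_n\le Cn$, and the proposition follows. $\diamondsuit$

## 5. Normal Perturbations of a Convex Table

As in [11], we deform a table by pushing its boundary along the normals. Our deformations are tiny and oscillate rapidly.

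Let $Q$ be a $C^\infty$ table. For $y\in\partial Q$, write $\nu(y)$ and $K(y)$ for the inward normal and the curvature operator at $y$. Let $e$ be a unit vector. Let $\chi$ be a smooth function on $\mathbb R^{d+1}$ such that $|\chi(y)|$ is less than the smallest principal curvature at $y$, for every $y\in\partial Q$. Consider the hypersurface
$$y\longmapsto y-N^{-2}\chi(y)\cos\big(N\langle e,y\rangle\big)\,\nu(y),\qquad y\in\partial Q.$$
It converges to $\partial Q$ in $C^1$ as $N\to\infty$. Its curvature operator at the image of $y$ is
$$K(y)+\chi(y)\cos\big(N\langle e,y\rangle\big)\,(ee^t)^{\nu(y)}+O(1/N).\tag{8}$$
So for large $N$ it bounds a $C^\infty$ table $Q_N$.

Let $\mathcal G_r$ be the space of continuous, compactly supported functions of $n$-chains that vanish unless $|x_i-x_j|\ge r$ for all $i\ne j$. For $G\in\mathcal G_r$, let $M_{\chi,e}G$ be the mean value of $G$ when each $K_j$ is replaced by
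$$K_j+\chi(x_j)\cos\vartheta_j\,(ee^t)^{\nu_j},$$
with independent uniform angles $\vartheta_j$. The operators $M_{\chi,e}$ preserve $\mathcal G_r$ and commute with each other.

**Lemma 5.1.** *If the support of $\chi$ has diameter less than $r$ and $G\in\mathcal G_r$, then*
$$\int G\,dD_n(Q_N)\longrightarrow\int M_{\chi,e}G\,dD_n(Q)\qquad\text{as }N\to\infty.$$

**Proof:** Let $\mathbf c$ be a chain of $Q_N$, and let $y_j\in\partial Q$ be the point whose image is $x_j$. Let $\mathbf c^\circ$ be obtained from $\mathbf c$ by replacing every $K_i$ with $K(y_i)^{\nu_i}$. Let $\mathbf c^j$ be obtained from $\mathbf c^\circ$ by adding $\chi(y_j)\cos(N\langle e,y_j\rangle)(ee^t)^{\nu_j}$ to its $j$-th curvature only.

If the points $x_i$ are $r$-separated and $N$ is large, at most one $y_j$ lies in the support of $\chi$. By (8), we therefore have, uniformly,
$$G(\mathbf c)=G(\mathbf c^\circ)+\sum_{j=0}^n\big(G(\mathbf c^j)-G(\mathbf c^\circ)\big)+o(1).$$
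The function $M_{\chi,e}G$ has the same decomposition, with the $j$-th term averaged over $\vartheta_j$. So it is enough to treat each term separately.

The measure $\mu_{Q_N}$ is invariant. In the integral of $G(\mathbf c^j)$ we may thus take the state $(y,v)=(y_j,v_j)$ at time $j$ as the variable of integration. Since $\partial Q_N\to\partial Q$ in $C^1$, the density of $\mu_{Q_N}$ in these variables converges uniformly to that of $\mu_Q$. For the same reason, $\mathbf c^\circ$ converges locally uniformly to the chain of $Q$ that passes through $(y,v)$ at time $j$. Hence the integral equals
$$\int H\big(y,v,N\langle e,y\rangle\big)\,d\mu_Q(y,v)+o(1).$$
Here $H(y,v,\vartheta)$ is the value of $G$ on that chain of $Q$, with $\chi(y)\cos\vartheta\,(ee^t)^{\nu(y)}$ added to its $j$-th curvature. The function $H$ is continuous, compactly supported in $(y,v)$, and periodic in $\vartheta$.

The function $\langle e,y\rangle$ has only two critical points on $\partial Q$, so its distribution is absolutely continuous. Approximate $H$ uniformly by trigonometric polynomials in $\vartheta$ and apply the Riemann–Lebesgue lemma. The integral converges to the integral of the mean of $H$ over $\vartheta$, which is the required limit. The term $G(\mathbf c^\circ)$ is treated in the same way and has no oscillating part. $\diamondsuit$

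Call a pair $(Q,a)$ *admissible* if $Q$ is analytic, $0<a<\min(1,\kappa_-)/2$, and every table within distance $4a$ of $Q$ belongs to $\mathcal B$.

**Proposition 5.2.** *Let $(Q,a)$ be admissible and $n\ge1$. There are analytic tables $Q^{(i)}$, with $\operatorname{dist}(Q^{(i)},Q)<2a$, such that for every $b\in[0,1]$*
$$D_n(Q^{(i)},b)\longrightarrow D_n(Q,a,b).$$

**Proof:** Adding the independent terms $b(W_j')^{\nu_j}$ is a weakly continuous operation on laws. So it is enough to obtain $D_n(Q^{(i)})\to D_n(Q,a)$.

By Lemma 2.2, the probability $D_n(Q,a)$ is carried by the open set of chains with distinct points. Convergence to it can therefore be tested on a countable family of functions in $\bigcup_r\mathcal G_r$. Given finitely many $G\in\mathcal G_r$, we must find one table for which their integrals are as close as we like to $\int G\,dD_n(Q,a)$.

Let $\delta>0$. Choose smooth functions $\chi_1,\dots,\chi_s$ with values in $[0,a/p]$ and disjoint supports of diameter less than $r$. Choose them so that $\sum_l\chi_l=a/p$ on $\partial Q$, except on a set of relative area less than $\delta$. List the $sp$ operators $M_{\chi_l,e_i}$ as $M_1,\dots,M_{sp}$. Each $x_j$ is uniformly distributed on $\partial Q$, so
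$$\Big|\int M_1\cdots M_{sp}G\,dD_n(Q)-\int G\,dD_n(Q,a)\Big|\le2(n+1)\,\delta\,\sup|G|.$$

Starting from $Q_0=Q$, we build $C^\infty$ tables $Q_1,\dots,Q_{sp}$ one after the other. The table $Q_h$ is the perturbation of $Q_{h-1}$ associated with $M_h$. By Lemma 5.1, we can take its frequency $N$ so large that, for each of the given functions,
$$\Big|\int M_{h+1}\cdots M_{sp}G\,dD_n(Q_h)-\int M_h\cdots M_{sp}G\,dD_n(Q_{h-1})\Big|<\frac\delta{sp}.$$

Each point lies in the support of at most one $\chi_l$, and that function is used $p$ times. By (8), the total change of curvature is at most $a$, plus an error that is small when the frequencies are large. So every step is legitimate, and $\operatorname{dist}(Q_{sp},Q)<3a/2$.

Adding the inequalities, we see that $Q_{sp}$ has the required integrals up to $O(\delta)$. Finally, $D_n$ is continuous in the $C^2$ topology, so we may replace $Q_{sp}$ by a nearby analytic table. $\diamondsuit$

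## 6. Reduction of the Randomness

Proposition 5.2 controls only finite times, while the exponents concern infinite time. The next proposition links the two. The order of the choices in its proof is essential: the new, smaller amplitude is fixed first, then the time, and only then the new table.

**Proposition 6.1.** *Let $(Q,a)$ be admissible, let $\varepsilon>0$, and let $\mathcal U$ be a neighbourhood of $D_N(Q,a)$ for some $N\ge1$. Then there is an admissible pair $(Q',a')$ such that*

1. $\operatorname{dist}(Q',Q)<2a$ *and* $a'<a/2$;
2. $D_N(Q',a')\in\mathcal U$;
3. $\Lambda_k(Q',a')>\Lambda_k(Q,a)-\varepsilon$ *for* $1\le k\le d$.

**Proof:** We may assume that $\mathcal U$ is open. Choose $n$ with $\omega(a)/n<\varepsilon/4$. By continuity, there is $a'\in(0,a/2)$ such that $D_N(Q,a,a')\in\mathcal U$ and
$$\Lambda_k^n(Q,a,a')>\Lambda_k^n(Q,a)-\varepsilon/4\qquad\text{for }1\le k\le d.$$
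Proposition 4.1, applied with the amplitude $a$, gives
$$\Lambda_k(Q,a,a')>\Lambda_k^n(Q,a)-\varepsilon/2\ge\Lambda_k(Q,a)-\varepsilon/2.$$

Next choose $n'\ge N$ with $\omega(a')/n'<\varepsilon/4$. Apply Proposition 5.2 with time $n'$ and $b=a'$. It yields an analytic table $Q'$ with $\operatorname{dist}(Q',Q)<2a$, with $D_N(Q',a')\in\mathcal U$, and with
$$\Lambda_k^{n'}(Q',a')>\Lambda_k^{n'}(Q,a,a')-\varepsilon/4\ge\Lambda_k(Q,a,a')-\varepsilon/4.$$
The pair $(Q',a')$ is admissible, because $2a+4a'<4a$.

Now apply Proposition 4.1 to $Q'$, with the amplitude $a'$. Its constant is the same for all tables in $\mathcal B$, so
$$\Lambda_k(Q',a')\ge\Lambda_k^{n'}(Q',a')-\varepsilon/4>\Lambda_k(Q,a)-\varepsilon.\qquad\diamondsuit$$

## 7. Density of Hyperbolic Billiards

It remains to pass from mean values to statements about almost every point. For $1\le k\le d$ and $\tau>0$, define continuous functions of $n$-chains by
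$$\gamma_k^n=2s_k^n-s_{k-1}^n-s_{k+1}^n,\qquad \Gamma_\tau^n=\min\Big(1,\ \frac1\tau\min_{1\le k\le d}\gamma_k^n\Big).$$
The number $n\gamma_k^n$ is the logarithm of the ratio between the $k$-th and $(k+1)$-th singular values of $A^n$. So $\gamma_k^n\ge0$ and $0\le\Gamma_\tau^n\le1$. As $n\to\infty$, $\gamma_k^n$ tends to $\lambda_k-\lambda_{k+1}$ almost everywhere, with or without randomness.

**Definition 7.1.** A pair $(Q,a)$, with $a\ge0$, is *$(n,\tau,\delta)$-separated* if
$$\int\Gamma_\tau^n\,dD_n(Q,a)\ge1-\delta\qquad\text{and}\qquad\Lambda_k^n(Q,a)-\Lambda_k(Q,a)\le\delta\tau\quad\text{for }1\le k\le d.$$
It is *strictly* separated if all these inequalities are strict.

**Lemma 7.2.** *If $Q\in\mathcal B$ and $a,\delta>0$, then $(Q,a)$ is strictly $(n,\tau,\delta)$-separated for some $n$ and $\tau$.*

**Proof:** By Proposition 3.3, the gaps $\lambda_k-\lambda_{k+1}$ are positive almost everywhere. So for small $\tau$ the integral of $\Gamma_\tau^n$ tends to a limit greater than $1-\delta$ as $n\to\infty$. Fix such a $\tau$. Since $\Lambda_k^n\to\Lambda_k$, any large $n$ will do. $\diamondsuit$

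**Lemma 7.3.** *If $(Q,0)$ is $(n,\tau,\delta)$-separated, then the billiard in $Q$ has simple spectrum outside a set of measure at most $(4d+2)\delta$.*

**Proof:** Let a bar denote conditional expectation with respect to the $T$-invariant sets. Put $\sigma_k=\lambda_1+\dots+\lambda_k$. By Kingman's theorem, $\sigma_k\le\bar s_k^n$ almost everywhere, for $0\le k\le d+1$. Hence, for $1\le k\le d$,
$$\lambda_k-\lambda_{k+1}=2\sigma_k-\sigma_{k-1}-\sigma_{k+1}\ge\bar\gamma_k^n-2(\bar s_k^n-\sigma_k)\ge\tau\bar\Gamma_\tau^n-2(\bar s_k^n-\sigma_k).$$
The non-negative functions $1-\bar\Gamma_\tau^n$ and $\bar s_k^n-\sigma_k$ have integrals at most $\delta$ and $\delta\tau$. By Markov's inequality, $\bar\Gamma_\tau^n>1/2$ outside a set of measure at most $2\delta$. Likewise, for each $k$, $\bar s_k^n-\sigma_k<\tau/4$ outside a set of measure at most $4\delta$.

At all remaining points $\lambda_1>\dots>\lambda_{d+1}$. By the symmetry of the exponents, the spectrum is simple there. $\diamondsuit$

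**Theorem 1.** *Let $d\ge1$. Every convex body in $\mathbb R^{d+1}$ with $C^2$ boundary and positive curvature can be approximated, in the $C^2$ topology, by bodies of the same class whose billiard map has $2d$ distinct, non-zero Lyapunov exponents at almost every point.*

**Proof:** Take $\mathcal B$ to be an arbitrarily small ball around the given table. Analytic tables are dense, so there is an admissible pair $(Q_1,a_1)$.

We construct admissible pairs $(Q_i,a_i)$ and numbers $n_i,\tau_i$ with these properties:

- $\operatorname{dist}(Q_{i+1},Q_i)<2a_i$ and $a_{i+1}<a_i/2$;
- $(Q_i,a_i)$ is strictly $(n_j,\tau_j,1/j)$-separated for every $j\le i$.

Lemma 7.2 gives $n_1$ and $\tau_1$. Suppose the construction has reached step $i$, and let $N=\max_{j\le i}n_j$. The finitely many strict inequalities satisfied by $(Q_i,a_i)$ remain true if the law $D_N$ changes slightly and none of the numbers $\Lambda_k$ decreases by more than a small $\varepsilon$. Proposition 6.1 provides a pair $(Q_{i+1},a_{i+1})$ with exactly these properties. Lemma 7.2 then gives $n_{i+1}$ and $\tau_{i+1}$.

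The sequence $Q_i$ is Cauchy, so it converges to a table $Q_\infty\in\mathcal B$, and $a_i\to0$. Fix $j$ and let $i\to\infty$. By continuity,
$$\int\Gamma_{\tau_j}^{n_j}\,dD_{n_j}(Q_i,a_i)\to\int\Gamma_{\tau_j}^{n_j}\,dD_{n_j}(Q_\infty),\qquad \Lambda_k^{n_j}(Q_i,a_i)\to\Lambda_k^{n_j}(Q_\infty).$$
By upper semicontinuity,
$$\Lambda_k(Q_\infty)\ge\limsup_{i\to\infty}\Lambda_k(Q_i,a_i).$$
Hence $(Q_\infty,0)$ is $(n_j,\tau_j,1/j)$-separated for every $j$. By Lemma 7.3, the billiard in $Q_\infty$ has simple spectrum almost everywhere. Since $\lambda_d>\lambda_{d+1}=-\lambda_d$, no exponent is zero. $\diamondsuit$

## 8. Conclusions and Comments

In the plane, having an elliptic 2-periodic orbit is a $C^2$-open condition. On this open set two opposite behaviours are dense. By [11], the elliptic orbit can be surrounded by KAM curves. By Theorem 1, almost every point of the phase space can be hyperbolic, including almost every point near the elliptic orbit. The second kind of table has no regular motion of positive measure, even though it has an elliptic orbit.

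Some restriction on smoothness is unavoidable, since Lazutkin's theorem [18] excludes sufficiently smooth hyperbolic tables in the plane. Our tables have continuous curvature, but the construction gives no modulus of continuity for it. The reason is that Proposition 5.2 has no rate: we do not know how high the frequencies must be for a given time. Can the curvature of a hyperbolic table be Hölder continuous?

This point also limits what we can conclude. The billiard map in Theorem 1 is only known to be $C^1$, so Pesin theory does not apply to it. We have not proved that these billiards have positive metric entropy, nor that they are ergodic. Both questions remain open.

Finally, we have proved density and not genericity. By the theorem of Mañé and Bochi [6, 7], a $C^1$-generic area preserving surface diffeomorphism is either Anosov or has zero exponents almost everywhere. The proof uses perturbations that are local in phase space, and billiards do not allow these. Is the billiard in a generic $C^2$ table hyperbolic, or do its exponents vanish?

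## References

[1] L. Arnold and N. D. Cong, Linear cocycles with simple Lyapunov spectrum are dense in $L^\infty$, *Ergodic Theory Dynam. Systems* 19 (1999).

[2] A. Avila, Density of positive Lyapunov exponents for $SL(2,\mathbb R)$-cocycles, *J. Amer. Math. Soc.* 24 (2011).

[3] A. Avila and J. Bochi, A formula with some applications to the theory of Lyapunov exponents, *Israel J. Math.* 131 (2002).

[4] A. Avila and M. Viana, Extremal Lyapunov exponents: an invariance principle and applications, *Invent. Math.* 181 (2010).

[5] M. Bessa, G. Del Magno, J. Lopes Dias, J. P. Gaivão and M. J. Torres, Billiards in generic convex bodies have positive topological entropy, arXiv:2201.01362.

[6] J. Bochi, Genericity of zero Lyapunov exponents, *Ergodic Theory Dynam. Systems* 22 (2002).

[7] R. Mañé, Oseledec's theorem from the generic viewpoint, *Proceedings of the International Congress of Mathematicians*, Warsaw, 1983.

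[8] L. A. Bunimovich, On the ergodic properties of nowhere dispersing billiards, *Comm. Math. Phys.* 65 (1979).

[9] L. A. Bunimovich and G. Del Magno, Semi-focusing billiards: hyperbolicity, *Comm. Math. Phys.* 262 (2006).

[10] L. A. Bunimovich and A. Grigo, How smooth can convex chaotic billiard tables be?, arXiv:1806.02961.

[11] M. J. Dias Carneiro, S. Oliffson Kamphorst and S. Pinto de Carvalho, Elliptic islands on strictly convex billiards, arXiv:math/0201096.

[12] V. Donnay, Using integrability to produce chaos: billiards with positive entropy, *Comm. Math. Phys.* 141 (1991).

[13] W. Fan and B. Hasselblatt, Uniformly hyperbolic strictly convex billiards, arXiv:2610.26441.

[14] W. Fan and B. Hasselblatt, Strictly convex ergodic billiards, arXiv:2610.28247.

[15] H. Furstenberg, Noncommuting random products, *Trans. Amer. Math. Soc.* 108 (1963).

[16] I. Ya. Goldsheid and G. A. Margulis, Lyapunov indices of a product of random matrices, *Russian Math. Surveys* 44 (1989).

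[17] O. Knill, Positive Lyapunov exponents for a dense set of bounded measurable $SL(2,\mathbb R)$-cocycles, *Ergodic Theory Dynam. Systems* 12 (1992).

[18] V. F. Lazutkin, The existence of caustics for a billiard problem in a convex domain, *Math. USSR Izv.* 7 (1973).

[19] F. Ledrappier, Positivity of the exponent for stationary sequences of matrices, in *Lyapunov Exponents*, Lecture Notes in Math. 1186, Springer, 1986.

[20] K. Mahler, On some inequalities for polynomials in several variables, *J. London Math. Soc.* 37 (1962).

[21] R. Schneider, *Convex Bodies: The Brunn–Minkowski Theory*, 2nd ed., Cambridge University Press, 2014.

[22] M. Wojtkowski, Principles for the design of billiards with nonvanishing Lyapunov exponents, *Comm. Math. Phys.* 105 (1986).

[23] M. Wojtkowski, Linearly stable orbits in 3 dimensional billiards, *Comm. Math. Phys.* 129 (1990).

[24] Z. Xia and P. Zhang, Homoclinic points for convex billiards, arXiv:1310.5279.
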